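\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\dist}{\mathbf d}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{zau}{Remark}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]

\begin{document}
\title[Fractional and mixed equations below the pathwise threshold]{Stochastic differential equations with multiplicative fractional noise below the pathwise regularity threshold}
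\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove weak existence, uniqueness in law and stability for multidimensional equations driven by fractional Brownian motion with Hurst index $H\in(1/3,1)$, when the noise coefficient is elliptic and H\"older continuous of order greater than $(1-H)/(2H)$. This is half of the regularity needed to define the equation pathwise. For mixed equations with $H>1/2$ and a nondegenerate Wiener part, the corresponding order is $3/2-2H$. In dimension two and higher, stability fails at both thresholds and below them.
\end{abstract}
\maketitle

\section*{Introduction}
Fractional Brownian motion (fBm) with Hurst index $H\in(0,1)$ is the centered Gaussian process $B^H$ with $B^H_0=0$ and $E(B^H_t-B^H_s)^2=\abs{t-s}^{2H}$. For $H\ne1/2$ it is neither a semimartingale nor a Markov process, so equations driven by it are usually solved path by path. This requires much smoother coefficients than the theory of diffusions does.

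We study the equation in $\R^d$
\begin{equation}\label{main}
X_t=x+\int_0^ta(X_s)\,ds+\int_0^tb(X_s)\,dW_s+\int_0^tc(X_s)\,dB^H_s,\quad t\in[0,T],
\end{equation}
where the Wiener process $W$ and the fBm $B^H$ are multidimensional. For $H>1/2$ its unique solvability was proved by Kubilius \cite{Kub}, by Guerra and Nualart \cite{GN}, and, for dependent noises, by Mishura and Shevchenko \cite{MS}, whose paper is our starting point. Rougher drivers are treated in \cite{FHL}. In all these results $c$ is differentiable.

Suppose that $b=0$ and $c\in\cC^\gamma$. The Young or rough integral in \eqref{main} is defined for $\gamma>(1-H)/H$, and the deterministic theory gives uniqueness for $\gamma>1/H$ \cite{Lyons,NR,CQ,Davie08}. For elliptic $c$ and $H>1/3$, Matsuda and Mayorcas \cite{MM}, improving on \cite{MP}, proved pathwise uniqueness for
\[
\gamma>\frac1{2H}\vee\frac{1-H}H,
\]
and raised the question of which assumptions give uniqueness in law. Less regular coefficients have been handled in dimension one or under structural conditions \cite{TV,HTV}.

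For diffusions, uniqueness in law comes from the Kolmogorov equation \cite{SV,ZZ}. This approach was recently extended to It\^o--Young equations in \cite{BCLL}, but it is not available without a Wiener part. For additive fBm with $H\le1/2$, Butkovsky and Mytnik \cite{BM} proved uniqueness in law for drifts of regularity greater than $-(1-H)/(2H)$. For the heat equation with an elliptic H\"older coefficient in front of an It\^o noise, see \cite{Han}.

Here we answer the question for multiplicative fractional noise. In each of the following cases we prove that \eqref{main} has a weak solution, that it is unique in law, and that it is the limit in law of the solutions of regularized equations.
\begin{enumerate}[(I)]
\item $H\in(1/3,1)$, $b=0$, the matrix $cc^\top$ is uniformly positive definite,
\[
c\in\cC^\gamma\quad\text{with}\quad\gamma>\frac{1-H}{2H},
\]
and $a$ has regularity greater than $-(1-H)/(2H)$.
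\item $H\in(1/2,1)$, the matrix $bb^\top$ is uniformly positive definite, and $a,b,c$ have regularities greater than $-1/2$, $1/2$ and $3/2-2H$, respectively. The noises may be dependent, provided that $W$ has a nondegenerate Wiener summand independent of everything else.
\end{enumerate}
Thus in case (I) uniqueness in law holds whenever the equation makes pathwise sense, and the equation remains well posed down to half of that regularity. In the latter range the integral is defined by approximation, in a class of controlled processes (Definition~\ref{def-sol}). In case (II) with $H>3/4$, the coefficient $c$ may be bounded measurable or even a distribution. For $d\ge2$ both exponents for $c$ are optimal for stability: it fails at the critical exponent, and below it arbitrarily small smooth perturbations of a constant coefficient send the solution to infinity.

The proof combines two estimates. First, a solution stays within distance $\eps$ of the solution of the equation regularized at scale $\eps$ for a time $\eps^{1-2\mu}$, where $\mu>0$ is available exactly above the threshold. Second, the \emph{law} of the regularized solution is almost Lipschitz in the initial point, uniformly in the regularization. Hence the $\eps^{2\mu-1}$ local errors of size $\eps$ can be added up in law, with no pathwise stability on $[0,T]$.

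Several ideas are borrowed. Lemma~\ref{lem-aver} is an averaging estimate in the tradition of \cite{Davie07,CG,Le}, and it uses conditioning with a time lag as in \cite{Ger,MP,MM}. The linearization in Lemma~\ref{lem-local} follows \cite{Le,MM}. Couplings were used for uniqueness in law in \cite{KS,BM}, and repeated coupling attempts for fBm appear in \cite{Hairer}. Adding local errors by means of an almost Lipschitz flow is the device of \cite{Sha}. The main new points are the coupling across scales in Lemma~\ref{lem-coupling}, the estimates below the pathwise threshold, and the example in Section~5.

Section~1 contains the definitions and hypotheses. Section~2 gives estimates that are uniform under regularization. In Section~3 we compare the law of an arbitrary solution with that of its smooth approximation. The main theorem is proved in Section~4 and its optimality in Section~5.

\section{Basic definitions and assumptions}

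\subsection{Driving process, integrals and norms}
To treat (I) and (II) together, we write the equation as
\begin{equation}\label{gen}
X_t=x+\sum_{j=1}^m\int_0^tV_j(X_s)\,dZ^j_s .
\end{equation}
Here $Z=(Z_t)_{t\in\R}$ is a continuous process in $\R^m$ with $Z_0=0$. Its components have exponents $\alpha_i$ with
\[
\alpha=\alpha_1=\dots=\alpha_{m_0}\le\alpha_i\le1,\qquad 1/3<\alpha<1 .
\]
We write $f_{s,t}=f_t-f_s$, and $\norm{\cdot}_q$ is the norm in $L^q(\Omega)$. The law of $Z$ is fixed and has the following properties.
\begin{enumerate}
\item[(Z1)] There are continuous iterated integrals $\ZZ^{ij}_{s,t}$, $0\le s\le t$, satisfying $\ZZ^{ij}_{s,t}=\ZZ^{ij}_{s,u}+\ZZ^{ij}_{u,t}+Z^i_{s,u}Z^j_{u,t}$. Each $\ZZ_{s,t}$ is a.s.\ a measurable function of $(Z_{s,r})_{r\in[s,t]}$. For all $q\ge1$ and $0\le s\le t\le T+1$,
\[
\|Z^i_{s,t}\|_q\le C_q(t-s)^{\alpha_i},\qquad\|\ZZ^{ij}_{s,t}\|_q\le C_q(t-s)^{\alpha_i+\alpha_j}.
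\]
\item[(Z2)] In law, $Z=Z^0+(\kappa B,0)$, where $\kappa>0$ and $B$ is an $m_0$-dimensional fBm with index $\alpha$, independent of the process $Z^0$.
\end{enumerate}
In case (I) we take $Z_t=(B^H_t,t)$ and $\alpha=H$, with the canonical iterated integrals \cite{CQ,FV}. In case (II) we take $Z_t=(W_t,B^H_t,t)$ and $\alpha=1/2$. The integrals of $W$ against $W$ are then It\^o integrals, and all others are Young integrals. In this case (Z2) holds, for example, if $B^H$ is generated by a Wiener process whose correlation matrix with $W$ has norm less than one.

Set
\[
p_i=\frac{\alpha_i}\alpha,\quad\theta_*=\frac{1-\alpha}{2\alpha},\quad
\gamma_i^*=1+\theta_*-p_i=\frac{1+\alpha-2\alpha_i}{2\alpha},\quad J=\{i:\gamma_i^*\ge0\}.
\]
Note that $1\le p_i<3$, $0<\theta_*<1$ and $\alpha(2+\theta_*)>1$.

A \emph{pair} $(X,X')$ consists of continuous paths $X,X'^1,\dots,X'^m$ with $X'^i=0$ for $i\notin J$. We often denote it just by $X$. Its remainder is
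\[
R_{u,v}=R^X_{u,v}=X_{u,v}-\sum_{i\in J}X'^i_uZ^i_{u,v}.
\]
The pair is \emph{controlled} if, for some $\theta>\theta_*$, we have $R_{u,v}=O((v-u)^{\alpha(1+\theta)})$ and $X'^i_{u,v}=O((v-u)^{\alpha(1+\theta-p_i)})$ for $i\in J$. For smooth $f$ we then define $\int f(X)\,dZ^j$, as in \cite{Gub}, as the limit of the Riemann sums of
\begin{equation}\label{germ}
\Lambda_{u,v}=f(X_u)Z^j_{u,v}+\sum_{i\in J}\nabla f(X_u)X'^i_u\,\ZZ^{ij}_{u,v}.
\end{equation}
The limit exists by the sewing lemma \cite[Lemma~4.2]{FH}: if $\abs{\Lambda_{u,w}-\Lambda_{u,v}-\Lambda_{v,w}}\le M(w-u)^\beta$ with $\beta>1$, then the Riemann sums over $[s,t]$ converge, and each of them differs from $\Lambda_{s,t}$ by at most $C_\beta M(t-s)^\beta$. The last bound also holds on a finite set of times. The hypothesis is checked in Lemma~\ref{lem-int} below.

Let $\chi$ be a smooth even function equal to $1$ for $\abs\lambda\le1$ and to $0$ for $\abs\lambda\ge2$. Let $S_n$ be the Fourier multiplier $\chi(2^{-n}\lambda)$, and put $\Delta_0=S_0$, $\Delta_k=S_k-S_{k-1}$, $\eps_k=2^{-k}$. For $\gamma\in\R$, the space $\cC^\gamma$ consists of the tempered distributions with
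\[
\norm f_{\cC^\gamma}=\sup_{k\ge0}\eps_k^{-\gamma}\norm{\Delta_kf}_\infty<\infty.
\]
For $\gamma\in(0,1)$ these are the bounded $\gamma$-H\"older functions. We use two facts from \cite[Lemmas~2.1, 2.4]{BCD}. If $g$ has spectrum in $\{\abs\lambda\le2/\eps\}$, then $\|\nabla^lg\|_\infty\le C_l\eps^{-l}\norm g_\infty$. If the spectrum lies in $\{1/(2\eps)\le\abs\lambda\le2/\eps\}$ and $\xi$ is a Gaussian vector with covariance at least $\rho^2I$, then
\begin{equation}\label{heat}
\norm{Eg(\cdot+\xi)}_\infty\le Ce^{-\rho^2/(C\eps^2)}\norm g_\infty .
\end{equation}

\subsection{Estimates for integrals and increments}
Fix $\mu\in(0,1/8)$ so small that $\theta_*+2\mu<1$ and $\gamma_i^*+2\mu<0$ for $i\notin J$. Put
\[
\theta=\theta_*+\mu,\qquad\gamma_i=\gamma_i^*+2\mu .
\]
Then $0<\gamma_i<1$ for $i\in J$, and
\begin{equation}\label{exps}
\gamma_i+p_i=1+\theta+\mu,\qquad1/\alpha-2\theta=1-2\mu .
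\end{equation}
Also fix $\eta>0$, small in terms of $\mu$ and $\alpha$. In exponents, $A$ denotes an absolute constant which is increased finitely many times; we take $\eta$ so small that always $A\eta<\mu/2$.

Let $I\subset[0,T+1]$ be an interval of length $\abs I\le1$. We say that the noise is \emph{regular on $I$} if for all $[u,v]\subset I$, with $\ell=(v-u)^\alpha$,
\[
|Z^i_{u,v}|\le\ell^{p_i-\eta},\qquad|\ZZ^{ij}_{u,v}|\le\ell^{p_i+p_j-\eta}.
\]
By Kolmogorov's criterion (the proof of \cite[Theorem~3.1]{FH}, applied componentwise), these bounds hold with $\eta/2$ in place of $\eta$ and with a random factor having all moments. Hence, for all $q$ and $h\le1$,
\begin{equation}\label{noise}
P(\text{the noise is regular on all intervals of length}\le h)\ge1-C_qh^q .
\end{equation}
Let $K\ge1$ be a constant, specified in Section~1.3. A pair is \emph{regular on $I$} if the noise is and if, in the same notation,
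\[
|X'^i_u|\le K,\qquad|X'^i_{u,v}|\le\ell^{1+\theta-p_i}\quad(i\in J),\qquad\abs{R_{u,v}}\le\ell^{1+\theta}.
\]
In this case $\abs{X_{u,v}}\le C\ell^{1-\eta}$. Convex combinations of regular pairs are regular. A pair is \emph{nondegenerate} at time $t$ if $\sum_{i\le m_0}(X'^i_t\cdot y)^2\ge\abs y^2/(2K)$ for all $y\in\R^d$.

\begin{lem}\label{lem-int}
Let $X$ be regular on $[s,t]$, and put $\ell=(t-s)^\alpha$ and $\abs f_\ell=\ell\norm{\nabla f}_\infty+\ell^2\|\nabla^2f\|_\infty$. Then
\begin{equation}\label{int-a}
\Big|\int_s^tf(X)\,dZ^j-f(X_s)Z^j_{s,t}\Big|\le C\ell^{p_j-3\eta}\abs f_\ell .
\end{equation}
If $D$ is the difference of two pairs regular on $[s,t]$ and $|D'^i_s|\le\ell^{1+\theta-p_i}$ for $i\in J$, then
\begin{equation}\label{int-b}
\Big|\int_s^tf(X_u)D_{s,u}\,dZ^j_u\Big|\le C\ell^{1+\theta+p_j-4\eta}\big(\norm f_\infty+\abs f_\ell\big).
\end{equation}
\end{lem}
\begin{proof}
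For $[u,v]\subset[s,t]$ put $r=(v-u)^\alpha/\ell$. Both $U=X/\ell$ and $U=(X/\ell,\ell^{-1-\theta}D_{s,\cdot})$ satisfy
\[
|U'^i|\le C\ell^{-p_i},\qquad|U'^i_{u,v}|\le C\ell^{-p_i}r^{1+\theta-p_i},\qquad|R^U_{u,v}|\le Cr^{1+\theta},
\]
and therefore $\abs{U_{u,v}}\le C\ell^{-\eta}r^{1-\eta}$. Suppose that $\abs{\nabla F}+|\nabla^2F|\le M$ on the convex hull of the range of $U$. For the expression \eqref{germ} built from $F$ and $U$,
\begin{multline*}
\Lambda_{u,v}+\Lambda_{v,w}-\Lambda_{u,w}\\
=\Big(F(U)_{u,v}-\sum_i\nabla F(U_u)U'^i_uZ^i_{u,v}\Big)Z^j_{v,w}+\sum_i\big(\nabla F(U)U'^i\big)_{u,v}\ZZ^{ij}_{v,w}.
\end{multline*}
Now let $r=(w-u)^\alpha/\ell$. The first bracket is at most $CM(r^{1+\theta}+\ell^{-2\eta}r^{2-2\eta})$, and the second is at most $CM\ell^{-p_i}(r^{1+\theta-p_i}+\ell^{-\eta}r^{1-\eta})$. So the whole expression is at most $CM\ell^{p_j-3\eta}r^{2+\theta-\eta}$. Since $\alpha(2+\theta-\eta)>1$, the sewing lemma gives
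\[
\Big|\int_s^tF(U)\,dZ^j-F(U_s)Z^j_{s,t}\Big|\le CM\ell^{p_j-3\eta}.
\]
For \eqref{int-a} take $F(x)=f(\ell x)$. For \eqref{int-b} take $F(x,y)=f(\ell x)y$ and note that $\abs y\le C\ell^{-\eta}$ on the range of $U$.
\end{proof}

We use (Z2) only through the next lemma. Fix a smooth function $\psi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $I=[u,v]$ put $\psi_I(t)=\abs I^\alpha\psi((t-u)/\abs I)$. A complete filtration $(\cF_t)_{t\ge0}$ is \emph{admissible} if, for each $t$, the path $Z|_{(-\infty,t]}$ is $\cF_t$-measurable, and $\cF_t$ and $Z$ are conditionally independent given this path. All filtrations below are admissible.

\begin{lem}\label{lem-split}
There is $c_0>0$ with the following property. Let $s\ge0$, let $I_k\subset[s,\infty)$ be at most countably many intervals of bounded lengths, and let $w_k>0$ satisfy $\sum w_k\le c_0$. Then, on an extension of the probability space,
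\[
Z=\widehat Z+\sum_kw_k\psi_{I_k}\cdot(\xi_k,0),
\]
where the $\xi_k$ are independent standard Gaussian vectors in $\R^{m_0}$, jointly independent of $\cF_s\vee\sigma(\widehat Z)$.
\end{lem}
\begin{proof}
If $f(0)=0$ and $f'\in C_c^\infty$, the squared Cameron--Martin norm of $f$ for a scalar fBm with index $\alpha$ is a constant multiple of
\begin{equation}\label{CM}
\int_\R|\widehat{f'}(\lambda)|^2\abs\lambda^{2\alpha-1}d\lambda .
\end{equation}
For $f=\psi_I$ this is finite and does not depend on $I$. Hence, for small $c_0$, the covariance of a component of $\kappa B$ minus $\sum w_k^2\psi_{I_k}\otimes\psi_{I_k}$ is nonnegative definite. By (Z2), this gives the decomposition in law, with $(\xi_k)$ independent of $\widehat Z$.

On the given space, sample $(\widehat Z,(\xi_k))$ from its conditional law given $Z$, using new randomness. By admissibility, the conditional probability of an event of $\cF_s$ given $(\widehat Z,(\xi_k))$ is a function of $Z|_{(-\infty,s]}=\widehat Z|_{(-\infty,s]}$. This proves the independence.
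\end{proof}

\subsection{Assumptions}
We impose two hypotheses on the coefficients.
\begin{enumerate}
\item[(A)] \emph{Regularity}: each $V_i$ belongs to $\cC^\gamma$ for some $\gamma>\gamma_i^*$.
\item[(B)] \emph{Ellipticity}: for $\sigma=(V_1,\dots,V_{m_0})$, the matrix $\sigma\sigma^\top$ is uniformly positive definite.
\end{enumerate}
For the two choices of $Z$ made above, these are exactly the conditions in (I) and (II). Put $V^n=S_nV$. Decreasing $\mu$ if necessary, we choose $K$ and $n_0$ such that
\begin{equation}\label{class}
\norm{V_i}_{\cC^{\gamma_i}}\le K\ \ (i\le m),\qquad\norm{V_i}_\infty\le K\ \ (i\in J),\qquad\sigma\sigma^\top\ge K^{-1}I,
\end{equation}
and such that the same bounds hold for every $V^n$ with $n\ge n_0$. The constants $C,C_q$ may depend on $K$, $T$, $d$, the exponents and the law of $Z$. They do not otherwise depend on $V$, and they never depend on $n$ or on the solution.

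\begin{dfn}\label{def-sol}
A \emph{weak solution} of \eqref{gen} is a continuous process $X$, adapted to an admissible filtration on some probability space carrying $Z$, such that the pair with $X'^i=V_i(X)$, $i\in J$, has the following properties.
\begin{enumerate}[(i)]
\item For some $\beta>(1+\alpha)/2$, a.s.\ $\sup_{u<v}\abs{R_{u,v}}/(v-u)^\beta<\infty$.
\item For each $t$, $X_t=x+\lim_n\sum_j\int_0^tV^n_j(X)\,dZ^j$ in probability.
\end{enumerate}
\end{dfn}
By (i) and (A) the pair is controlled, so the integrals in (ii) exist. Solutions on $[s,T']\subset[0,T+1]$ with an $\cF_s$-measurable initial value are defined in the same way. Definitions by approximation go back to \cite{BC}, and (i) is an almost sure analogue of the class used in \cite{BM}.

\begin{zau}\label{rem-classical}
Adapted solutions in the usual sense satisfy Definition~\ref{def-sol}. Indeed, a filtration is admissible if the noise is obtained from an $(\cF_t)$-Wiener process by the usual causally invertible representation. A noise given for $t\ge0$ only is extended by sampling its past conditionally on $Z|_{[0,\infty)}$.

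Let $a$ be bounded and continuous. In case (I) with $\gamma>(1-H)/H$, a Young or rough solution satisfies (i) for every $\beta<1\wedge2H$. In case (II) with $c\in\cC^\gamma$, $\gamma>2-2H$, consider an It\^o--Young solution which is H\"older continuous of all orders below $1/2$. It satisfies (i) with some $\beta>3/4$, by Young's estimate for the fractional term and by localization and Kolmogorov's criterion for $\int_u^v(b(X_r)-b(X_u))\,dW_r$. The sums of \eqref{germ} against $W$ converge to It\^o integrals, since the sums of their second-order terms tend to zero in probability. In both cases (ii) is the continuity of the integrals in the coefficient.
\end{zau}

The coefficients $V^n$ are bounded together with all their derivatives. Therefore the equation with coefficients $V^n$ has a unique pathwise solution $\Phi^n_{s,t}(y;Z)$ starting from $y$ at time $s$ \cite[Chapter~8]{FH}. It has the flow property, is continuous in $y$ and in the coefficients, and by (Z1) is a measurable function of $y$ and $(Z_{s,r})_{r\in[s,t]}$. It satisfies (i) for every $\beta<\min(2\alpha,\min_{i\notin J}\alpha_i)$, and in particular with
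\begin{equation}\label{beta}
\beta>\alpha(1+\theta).
\end{equation}
We call $X^n_t=\Phi^n_{0,t}(x;Z)$ the \emph{smooth approximations}. Any given weak solution also satisfies \eqref{beta} once $\mu$ is small enough.

\section{Auxiliary properties of solutions and smooth approximations}

The first lemma does not use the equation. In its bound, $\sqrt N$ comes from a martingale and $\eps^\theta N$ from freezing $X'$.

\begin{lem}\label{lem-aver}
Let $(X,X')$ be an adapted pair on $[s_0,T']\subset[0,T+1]$ with $|X'^i|\le K$. Let $0<\eps<1$, and let $g$ be a bounded function with spectrum in $\{1/(2\eps)\le\abs\lambda\le2/\eps\}$. There is a random variable $\Xi$, with $\norm\Xi_q\le C_q$ for all $q$, such that
\[
\Big|\int_s^tg(X)\,dZ^j\Big|\le\Xi\norm g_\infty\eps^{p_j-A\eta}\big(1+\sqrt N+\eps^\theta N\big),\qquad N=(t-s)\eps^{-1/\alpha},
\]
for every interval $[s,t]$ on which the pair is regular and nondegenerate.
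\end{lem}
\begin{proof}
Assume $\norm g_\infty=1$. Put $\ell=\eps^{1-\eta}$ and $t_k=s_0+k\ell^{1/\alpha}$. For $k\ge1$ with $t_{k+1}\le T'$ define
\[
Y^k_r=X_{t_{k-1}}+\sum_iX'^i_{t_{k-1}}Z^i_{t_{k-1},r},\qquad\cI_k=\one_{E_k}\int_{t_k}^{t_{k+1}}g(Y^k)\,dZ^j .
\]
Here $E_k$ is the event that $X$ is nondegenerate at $t_{k-1}$ and the noise is regular on $[t_k,t_{k+1}]$. The pair $Y^k$ has constant derivative and zero remainder, so it is regular wherever the noise is. By \eqref{int-a}, $\abs{\cI_k}\le C\eps^{p_j-A\eta}$.

Apply Lemma~\ref{lem-split} to the single interval $[t_{k-1},t_k]$ with weight $c_0$. The vector $\xi$ does not affect $\cF_{t_{k-1}}$, the increments of $Z$ on $[t_k,t_{k+1}]$, or $E_k$. On $[t_k,t_{k+1}]$ it translates $Y^k$ by $c_0\ell\sum_{i\le m_0}X'^i_{t_{k-1}}\xi^i$. Thus averaging over $\xi$ replaces $g$ by its convolution with a Gaussian law whose covariance on $E_k$ is at least $c_0^2\ell^2I/(2K)$. We have $\ell/\eps=\eps^{-\eta}$. So \eqref{heat}, applied to $g$ and its derivatives, and \eqref{int-a} give
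\[
\abs{E[\cI_k\mid\cF_{t_{k-1}}]}\le C_q\eps^q\quad\text{for all }q .
\]
The variable $\cI_k$ is $\cF_{t_{k+1}}$-measurable. Burkholder's inequality, applied separately to even and odd $k$, shows that the ratios
\[
\frac{|\sum_{l\le k<l'}\cI_k|}{\eps^{p_j-A\eta}\sqrt{l'-l}}
\]
are bounded in every $L^q$. There are at most $C\eps^{-6}$ of them. Hence their maximum, multiplied by $\eps^\eta$, is a variable $\Xi_0$ bounded in every $L^q$.

Let $X$ be regular and nondegenerate on $[s,t]$, and let $[t_{k-1},t_{k+1}]\subset[s,t]$. Then $E_k$ occurs. The difference $D=X-Y^k$ and its derivative $D'$ vanish at $t_{k-1}$, and $g(X)-g(Y^k)=\int_0^1\nabla g(Y^k+wD)D\,dw$. Applying \eqref{int-b} on $[t_{k-1},t_{k+1}]$ and on $[t_{k-1},t_k]$, we get
\[
\Big|\int_{t_k}^{t_{k+1}}g(X)\,dZ^j-\cI_k\Big|\le C\eps^{\theta+p_j-A\eta}.
\]
There are at most $N$ such $k$. The rest of $[s,t]$ consists of at most three intervals of length at most $\ell^{1/\alpha}$, and each contributes at most $C\eps^{p_j-A\eta}$ by \eqref{int-a}. The claim follows with $\Xi=C(1+\Xi_0)$.
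\end{proof}

Let $X$ be a weak solution satisfying \eqref{beta}. There is $h_0>0$, depending only on the fixed constants, with the following property.
\begin{itemize}
\item[($*$)] If $\abs I\le h_0$, the noise is regular on $I$, and $\abs{R_{u,v}}\le(v-u)^{\alpha(1+\theta)}$ for all $[u,v]\subset I$, then $X$ is regular and nondegenerate on $I$.
\end{itemize}
Indeed, $\abs{X_{u,v}}\le C\ell^{1-\eta}$ gives $|X'^i_{u,v}|\le C\ell^{\gamma_i-\eta}=C\ell^{\mu-\eta}\ell^{1+\theta-p_i}$.

In particular, $X$ is a.s.\ regular on all sufficiently short intervals. For $k\ge1$, let $\Xi_{j,k}$ be the variable of Lemma~\ref{lem-aver} for $g=\Delta_kV_j$ and $\eps=\eps_k$. If $X$ is regular on all intervals of length at most $h$, that lemma and \eqref{exps} give
\begin{equation}\label{tail}
\sup_{s<t}\Big|\int_s^t\Delta_kV_j(X)\,dZ^j\Big|\le Ch^{-1}\Xi_{j,k}\,\eps_k^{1+2\theta+\mu-1/\alpha-A\eta}\le Ch^{-1}\Xi_{j,k}\,\eps_k^{2\mu}.
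\end{equation}
Consequently, a.s.\ for all $s<t$ simultaneously,
\begin{equation}\label{series}
X_{s,t}=\sum_j\sum_{k\ge0}\int_s^t\Delta_kV_j(X)\,dZ^j .
\end{equation}

The next estimate applies to the coefficients $V^n$ as well as to $V$, with the same constants.

\begin{lem}\label{lem-aprior}
Let $X$ be a weak solution on a subinterval of $[0,T+1]$ satisfying \eqref{beta}. For all $q$ and $h\le1$,
\[
P(X\text{ is regular on all intervals of length}\le h)\ge1-C_qh^q .
\]
\end{lem}
\begin{proof}
We may assume that $h$ is small. By \eqref{noise} and Markov's inequality, outside an event of probability $C_qh^q$ the noise is regular on all intervals of length at most $h$, and $\Xi_{j,k}\le\eps_k^{-\eta}$ whenever $\eps_k<h^\alpha$. Fix such an outcome and put
\[
\rho(r)=\sup_{0<v-u\le r}\frac{\abs{R_{u,v}}}{(v-u)^{\alpha(1+\theta)}} .
\]
By \eqref{beta}, $\rho$ is continuous and $\rho(0+)=0$. In view of ($*$), it suffices to show that $\rho(r)\le1$ implies $\rho(r)\le1/2$ for $r\le h$.

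Suppose that $\rho(r)\le1$ and $t-s\le r$. Then $X$ is regular on $[s,t]$. Put $\ell=(t-s)^\alpha$. By \eqref{series}, $R_{s,t}=\sum_{j,k}R^{j,k}$, where
\[
R^{j,k}=\int_s^t\Delta_kV_j(X)\,dZ^j-\one_{j\in J}\Delta_kV_j(X_s)Z^j_{s,t}.
\]
For $\eps_k\ge\ell$ we use \eqref{int-a}. Since $\gamma_j<1$, and $\gamma_j<0$ for $j\notin J$,
\[
\sum_{\eps_k\ge\ell}|R^{j,k}|\le C\ell^{p_j-3\eta}\sum_{\eps_k\ge\ell}\big(\ell\eps_k^{\gamma_j-1}+\one_{j\notin J}\eps_k^{\gamma_j}\big)\le C\ell^{1+\theta+\mu-3\eta}.
\]
For $\eps_k<\ell$, Lemma~\ref{lem-aver} gives
\[
|R^{j,k}|\le C\eps_k^{1+\theta+\mu-A\eta}\Big((\ell/\eps_k)^{1/(2\alpha)}+\eps_k^\theta(\ell/\eps_k)^{1/\alpha}\Big)+C\one_{j\in J}\eps_k^{\gamma_j}\ell^{p_j-\eta}.
\]
By \eqref{exps}, the powers of $\eps_k$ in these three terms are $1/2+2\mu-A\eta$, $3\mu-A\eta$ and $\gamma_j$ with $j\in J$. All are positive, so the sum over $\eps_k<\ell$ is at most $C\ell^{1+\theta+\mu-A\eta}$. Thus $\abs{R_{s,t}}\le Ch^{\alpha\mu/2}\ell^{1+\theta}\le\ell^{1+\theta}/2$ for small $h$.
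\end{proof}

\section{A fundamental property of the laws of smooth approximations}

Let $X$ be a weak solution on $[0,T]$ satisfying \eqref{beta}. We first compare it pathwise with a smooth approximation over a short time.

\begin{lem}\label{lem-local}
Let $n\ge n_0$, $\eps=2^{-n}$, $M=\lceil T\eps^{2\mu-1}\rceil$ and $h=T/M$. For $[s,s+h]\subset[0,T]$,
\[
P\Big(\sup_{s\le t\le s+h}\abs{X_t-\Phi^n_{s,t}(X_s;Z)}>\eps\Big)\le C\eps .
\]
\end{lem}
\begin{proof}
We may assume that $\eps$ is small. Put $Y=\Phi^n_{s,\cdot}(X_s;Z)$, $D=X-Y$ and $X^w=Y+wD$ for $0\le w\le1$. For $1\le k\le n$, let $\Xi_{j,k}(w)$ be the variable of Lemma~\ref{lem-aver} for the pair $X^w$ and $g=\nabla\Delta_kV_j$. By construction it is measurable in $w$. Outside an event of probability $C\eps$, the pairs $X$ and $Y$ are regular on $[s,s+h]$, and
\[
\Xi_{j,k}\le\eps_k^{-\eta}\quad(k>n),\qquad\int_0^1\Xi_{j,k}(w)\,dw\le\eps^{-\eta}\quad(1\le k\le n).
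\]
Fix such an outcome.

Divide $[s,s+h]$ by points $t_l$ into $L=\lceil h\eps^{-1/\alpha}\rceil$ equal parts. Then $(t_{l+1}-t_l)^\alpha\asymp\eps$, and $L\asymp\eps^{-2\theta}$ by \eqref{exps}. Let $l_*$ be the first $l$ with $\abs{D_{t_l}}>\eps/2$, or $L$ if there is none. Whenever $\abs{D_t}\le\eps$,
\begin{equation}\label{Dprime}
|D'^i_t|=\abs{V_i(X_t)-V_i^n(Y_t)}\le C\eps^{\gamma_i}=C\eps^\mu\eps^{1+\theta-p_i},\qquad i\in J.
\end{equation}
So for $l<l_*$ the estimate \eqref{int-b} applies on $[t_l,t_{l+1}]$, and $\abs{D_{t_l,t}}\le C\eps^{1+\theta-\eta}\le\eps/2$ there. Hence $\abs D\le\eps$ on $[s,t_{l_*}]$. By \eqref{Dprime}, every $X^w$ is regular and nondegenerate on this interval.

For $l<l_*$ we have
\begin{equation}\label{linear}
D_{t_l,t_{l+1}}=G_{t_l,t_{l+1}}D_{t_l}+Q_{t_l,t_{l+1}}+e_l,
\end{equation}
where
\begin{gather*}
G_{u,v}=\sum_j\int_0^1\!\int_u^v\nabla V_j^n(X^w)\,dZ^j\,dw,\qquad Q_{u,v}=\sum_j\sum_{k>n}\int_u^v\Delta_kV_j(X)\,dZ^j,\\
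e_l=\sum_j\int_0^1\!\int_{t_l}^{t_{l+1}}\nabla V^n_j(X^w_t)D_{t_l,t}\,dZ^j_t\,dw .
\end{gather*}
Since $\|\nabla^rV^n_j\|_\infty\le C\eps^{\gamma_j-r}$ for $r=1,2,3$, the estimate \eqref{int-b} gives
\[
\abs{e_l}\le C\eps^{1+2\theta+\mu-4\eta}\le C\eps^{1+\mu/2}/L .
\]

Let $u<v\le t_{l_*}$ be grid points, and put $z=(v-u)/h\in[1/L,1]$ and $\ell=(v-u)^\alpha\ge\eps/C$. By \eqref{exps}, for all $\rho>0$,
\begin{equation}\label{scale}
\rho^{2\theta}(v-u)\rho^{-1/\alpha}\le Cz(\eps/\rho)^{1-2\mu}.
\end{equation}
Lemma~\ref{lem-aver} and \eqref{scale} with $\rho=\eps_k$ yield
\[
\abs{Q_{u,v}}\le C\sum_{k>n}\eps_k^{1+\mu-A\eta}\Big(\sqrt z\,(\eps/\eps_k)^{1/2-\mu}+z(\eps/\eps_k)^{1-2\mu}\Big)\le C\eps^{1+\mu/2}\sqrt z .
\]
In the same way, the terms of $G_{u,v}$ with $\eps\le\eps_k<\ell$ contribute at most
\[
C\eps^{-A\eta}\sum_{k\le n}\eps_k^\mu\sqrt z\,(\eps/\eps_k)^{1/2-\mu}\le C\eps^{\mu/2}\sqrt z .
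\]
By \eqref{int-a}, and \eqref{scale} with $\rho=\ell$, the terms with $\eps_k\ge\ell$ contribute at most
\[
C\ell^{\theta+\mu-3\eta}\le C\eps^{\mu-3\eta}\sqrt z\,(\eps/\ell)^{1/2-2\mu}\le C\eps^{\mu/2}\sqrt z .
\]

Let $[f]$ be the maximum of $\abs{f_{u,v}}/z^{1/2+\mu/8}$ over grid points $u<v\le t_{l_*}$, and let $\bar Q$ be $Q$ plus the partial sums of the $e_l$. Since $z\ge\eps^2/C$, we have proved that $[G]\le C\eps^{\mu/4}$ and $[\bar Q]\le C\eps^{1+\mu/4}$. Sum \eqref{linear} and apply the sewing bound on the grid to $\Lambda_{u,v}=G_{u,v}D_u$. As $D_s=0$, this gives
\[
[D]\le[\bar Q]+C[G][D].
\]
Therefore $|D_{t_{l_*}}|\le[D]\le C\eps^{1+\mu/4}<\eps/2$. It follows that $l_*=L$, and so $\abs D\le\eps$ on $[s,s+h]$.
\end{proof}

Next we show that an error of size $\eps$ changes the law of the future by little more than $\eps$. We try to merge two solutions at successively larger scales. A failed attempt increases their distance by some factor, but its probability is almost the reciprocal of that factor.

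\begin{lem}\label{lem-coupling}
Let $n\ge n_0$, $s\le T$ and $0<\eps<1$ be arbitrary. Let $y,\tilde y$ be $\cF_s$-measurable with $\abs{y-\tilde y}\le\eps$. On an extension of the probability space there is a process $\widetilde Z$, with the same conditional law given $\cF_s$ as $Z$, such that $Y=\Phi^n_{s,\cdot}(y;Z)$ and $\widetilde Y=\Phi^n_{s,\cdot}(\tilde y;\widetilde Z)$ satisfy
\[
E\Big[1\wedge\sup_{s\le t\le T}\big(|Y_t-\widetilde Y_t|+|Z_t-\widetilde Z_t|\big)\Big]\le C\eps^{1-\mu}.
\]
\end{lem}
\begin{proof}
We may assume that $\eps$ is small. Put $\nu=\mu\theta/4$; we may suppose that $\eta\le\mu\nu/8$. Let $\ell_k=\eps^{1-k\nu}$ and $k_*=\lfloor(1-\mu/2)/\nu\rfloor$, so that $\ell_{k_*}\le\eps^{\mu/2}$.

\emph{Construction.} Starting at $s$, place consecutive intervals, called rounds, numbered $k=1,\dots,k_*$. Round $k$ consists of consecutive intervals $I_{k,l}$, $l=0,1,2,\dots$, with
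\[
\abs{I_{k,l}}^\alpha=\ell_{k,l}:=2^{-l}\ell_k .
\]
The first $k$ rounds have total length at most $C\ell_k^{1/\alpha}\le1$. Apply Lemma~\ref{lem-split} to these intervals with $w_{k,l}=c_0(l+1)^{-2}/(2k_*)$. We shall take
\[
\widetilde Z=\widehat Z+\sum_{k,l}w_{k,l}\psi_{I_{k,l}}\cdot(\tilde\xi_{k,l},0),
\]
and we define the $\tilde\xi_{k,l}$ in chronological order.

Write $D=Y-\widetilde Y$ and $I_{k,l}=[u,v]$. Let $\cG_{k,l}$ be generated by $\cF_s$, $\widehat Z$, and the vectors $\xi,\tilde\xi$ of all earlier intervals. It determines both noises up to time $u$, and hence $Y_u$ and $\widetilde Y_u$. The vector $\xi_{k,l}$ is independent of it. With $\sigma=(V^n_1,\dots,V^n_{m_0})(\widetilde Y_u)$, put
\[
z=\frac{\sigma^\top(\sigma\sigma^\top)^{-1}D_u}{w_{k,l}\ell_{k,l}} .
\]
The total variation distance between $N(0,I)$ and $N(z,I)$ is at most $\abs z$. Using new randomness, we can therefore choose $\tilde\xi_{k,l}$ so that it is standard Gaussian given $\cG_{k,l}$ and
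\begin{equation}\label{fail}
P(\tilde\xi_{k,l}\ne\xi_{k,l}+z\mid\cG_{k,l})\le\abs z\le C(l+1)^2\abs{D_u}/\ell_{k,l}.
\end{equation}
Call the step \emph{successful} if $\tilde\xi_{k,l}=\xi_{k,l}+z$.

Successive conditioning in any finite subfamily shows that the $\tilde\xi_{k,l}$ are independent standard Gaussian vectors, independent of $\cF_s\vee\sigma(\widehat Z)$. Thus $\widetilde Z$ has the required conditional law. If $D$ vanishes at the end of a round, then $\tilde\xi=\xi$ at all later steps, so that $D$ stays zero and $Z-\widetilde Z$ stays constant.

\emph{Pathwise estimates.} Let $\Gamma$ be the event that $Y$ and $\widetilde Y$, each with its own noise, are regular on the union of all rounds. Lemma~\ref{lem-aprior}, applied to each of them separately, gives $P(\Gamma^c)\le C\eps$. On $\Gamma$, whatever the outcomes of the steps,
\begin{equation}\label{crude}
\abs D+|Z-\widetilde Z|\le\eps+C\ell_k^{1-\eta}\le\eps^{-2\eta}\ell_k\quad\text{during the first $k$ rounds.}
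\end{equation}
At a successful step the shift of the noise cancels $D_u$, so that
\[
D_v=\sum_{i\in J}\big(V_i^n(Y_u)-V^n_i(\widetilde Y_u)\big)Z^i_{u,v}+R^Y_{u,v}-R^{\widetilde Y}_{u,v}.
\]
By \eqref{exps}, on $\Gamma$ a successful step with $\abs{D_u}\le\ell_{k,l}$ therefore ends with $\abs{D_v}\le C_1\ell_{k,l}^{1+\theta}$.

Define $r_{k,0}=\eps^{-2\eta}\ell_{k-1}$ and $r_{k,l+1}=C_1\ell_{k,l}^{1+\theta}$. For small $\eps$ we have $r_{k,l}\le\ell_{k,l}$ for all $k,l$. Let $F_k$ be the event that some step $(k,l)$ starts with $\abs{D_u}\le r_{k,l}$ and is unsuccessful. On $\Gamma$, round $k$ starts with $\abs D\le r_{k,0}$, by \eqref{crude} or, for $k=1$, by assumption. On $\Gamma\setminus F_k$, induction on $l$ shows that every step of round $k$ starts with $\abs D\le r_{k,l}$ and is successful. By continuity, $D=0$ at the end of that round.

\emph{Conclusion.} By \eqref{fail},
\[
P(F_k\mid\cG_{k,0})\le C\sum_l(l+1)^2\frac{r_{k,l}}{\ell_{k,l}}\le C(\eps^{\nu-2\eta}+\ell_k^\theta)\le C\eps^{\nu-2\eta}.
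\]
Since $F_1,\dots,F_{k-1}\in\cG_{k,0}$, we get $P(F_1\cap\dots\cap F_k)\le(C\eps^{\nu-2\eta})^k$. Now split according to the first $k$ for which $F_k$ does not occur, and use \eqref{crude}. The expectation in the statement is at most
\[
C\eps+\sum_{k=1}^{k_*}(C\eps^{\nu-2\eta})^{k-1}\eps^{1-k\nu-2\eta}+(C\eps^{\nu-2\eta})^{k_*}\le C\eps^{1-\mu/2-\nu-2\eta/\nu}\le C\eps^{1-\mu}.
\]
Here we used that $k_*\le1/\nu$ does not depend on $\eps$.
\end{proof}

For two laws on $C([0,T];\R^{d+m})$, let $\dist$ be the infimum of $E[1\wedge\|U-\widetilde U\|_\infty]$ over their couplings $(U,\widetilde U)$. This distance metrizes weak convergence.

\begin{thm}\label{thm-fund}
For every weak solution $X$ satisfying \eqref{beta} and every $n\ge n_0$,
\[
\dist\big(\Law(X,Z),\Law(X^n,Z)\big)\le C2^{-n\mu}.
\]
\end{thm}
\begin{proof}
Take $\eps,M,h$ from Lemma~\ref{lem-local} and put $s_k=kh$. Let $U^k$ be equal to $X$ on $[0,s_k]$ and to $\Phi^n_{s_k,\cdot}(X_{s_k};Z)$ afterwards. Then $U^0=X^n$ and $U^M=X$.

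By Lemma~\ref{lem-local}, there is an event $E_k\in\cF_{s_{k+1}}$ of probability at least $1-C\eps$ on which $U^k$ and $U^{k+1}$ differ by at most $\eps$ on $[0,s_{k+1}]$. After $s_{k+1}$ both follow $\Phi^n$. Apply Lemma~\ref{lem-coupling} at time $s_{k+1}$ with $y=U^k_{s_{k+1}}$, taking $\tilde y=U^{k+1}_{s_{k+1}}$ on $E_k$ and $\tilde y=y$ otherwise. Replacing $Z$ by $\widetilde Z$ after $s_{k+1}$ does not change the law of $(U^{k+1},Z)$. Hence
\[
\dist\big(\Law(U^k,Z),\Law(U^{k+1},Z)\big)\le C\eps^{1-\mu}.
\]
Summing these $M\le C\eps^{2\mu-1}$ inequalities gives the bound $C\eps^\mu$.
\end{proof}

\section{Existence and uniqueness}

\begin{thm}\label{thm-main}
Assume \textup{(Z1), (Z2), (A)} and \textup{(B)}.
\begin{enumerate}[(a)]
\item For every $x\in\R^d$, equation \eqref{gen} has a weak solution. The law $P_{x,V}$ of $(X,Z)$ is the same for all weak solutions.
\item Let $x_r\to x$ and $V^{(r)}\to V$ in the sense of distributions. Suppose that \textup{(B)} holds uniformly in $r$, and that each sequence $(V_i^{(r)})_r$ is bounded in $\cC^\gamma$ for some $\gamma>\gamma_i^*$. Then $P_{x_r,V^{(r)}}\to P_{x,V}$ weakly.
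\item For every $\delta\in(0,1)$, $\dist(P_{x,V},P_{y,V})\le C_\delta\abs{x-y}^{1-\delta}$.
\end{enumerate}
In particular, these statements hold for equation \eqref{main} in cases \textup{(I)} and \textup{(II)}.
\end{thm}
\begin{zau}
By Remark~\ref{rem-classical}, part (a) gives uniqueness in law among all adapted Young solutions of $dX=c(X)\,dB^H$ for $H>1/2$ and elliptic $c\in\cC^\gamma$, in the whole Young range $\gamma>(1-H)/H$. The theorem also covers \eqref{main} with $H\in(1/3,1/2)$, $a$ and $c$ as in (I), independent $W$, and any $b$ of regularity greater than $1/2$. We do not claim that the condition on the It\^o coefficient $b$ is optimal.
\end{zau}
\begin{proof}
\emph{Existence.} By Lemma~\ref{lem-aprior}, the laws of the $X^n$ are tight. Pass to a subsequence and use the Skorokhod representation. We obtain copies of $(X^n,Z,\ZZ)$ that converge a.s., locally uniformly, to a triple $(X,Z,\ZZ)$. The law of the noise is the same in all of them.

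The completed filtration generated by the limit is admissible. Indeed, let $F$ be a bounded continuous functional of the paths up to time $t$, let $G$ be bounded and measurable, and put $G_t(Z)=E[G(Z)\mid Z|_{(-\infty,t]}]$. Then $E[F(X^n,Z)(G-G_t)(Z)]=0$. This identity passes to the limit, because $G-G_t$ can be approximated in $L^1(\Law Z)$ by bounded continuous functions.

For $i\in J$ we have $V_i^n\to V_i$ uniformly, so the inequalities defining regularity also pass to the limit. By Lemma~\ref{lem-aprior} and Fatou's lemma, $X$ is regular on all intervals of length at most $h$ with probability at least $1-Ch$. This proves (i) with $\beta=\alpha(1+\theta)$.

Fix $k$. Over a fixed partition, the Riemann sums of \eqref{germ} for $V_j^k(X^n)$ converge to those for $V_j^k(X)$. On the events of Lemma~\ref{lem-aprior} these sums approximate the integrals uniformly in $n$, by the sewing bound. Hence the integrals of $V^k_j(X^n)$ converge in probability to $\int_0^tV_j^k(X)\,dZ^j$. On the other hand, \eqref{tail}, \eqref{series} and Lemma~\ref{lem-aprior} give, for $n>k$ and $\delta>0$,
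\[
P\Big(\Big|X^n_t-x-\sum_j\int_0^tV_j^k(X^n)\,dZ^j\Big|>\delta\Big)\le Ch+C(h\delta)^{-1}2^{-2\mu k}.
\]
Letting $n\to\infty$, then $k\to\infty$, and then $h\to0$, we obtain (ii).

\emph{Uniqueness.} Given two weak solutions, choose $\mu$ so small that both satisfy \eqref{beta}. By Theorem~\ref{thm-fund}, both laws are equal to $\lim_n\Law(X^n,Z)$.

\emph{Stability.} In (b), choose $\mu$, $K$ and $n_0$ that serve for $V$ and for all $V^{(r)}$. The solutions constructed above satisfy \eqref{beta} with $\mu/2$ in place of $\mu$. So Theorem~\ref{thm-fund} gives
\[
\dist\big(P_{x_r,V^{(r)}},P_{x,V}\big)\le C2^{-n\mu/2}+\dist\big(P_{x_r,S_nV^{(r)}},P_{x,S_nV}\big).
\]
For fixed $n$, the functions $S_nV^{(r)}$ and all their derivatives are bounded uniformly in $r$ and converge locally uniformly. Hence the last term tends to zero as $r\to\infty$. Letting $n\to\infty$ proves (b).

For (c), take $\mu\le\delta$, apply Lemma~\ref{lem-coupling} with $s=0$ and $\eps=\abs{x-y}<1$, and let $n\to\infty$.
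\end{proof}

\section{Optimality of the exponents}

Let $m_0=d\ge2$, $T=1$ and $x=0$. Let the components of $Z$ be independent fBms with their canonical iterated integrals. Consider the constant coefficients $V_i=e_i$ for $i\le d$ and $V_i=0$ for $i>d$, for which the solution is $(Z^1,\dots,Z^d)$. Fix $j\ge2$, add to $V_j$ the smooth field
\[
g_\eps(y)=\eps^\gamma\big(\cos(y_1/\eps),\,\sin(y_1/\eps),\,0,\dots,0\big),
\]
and let $X^\eps$ be the classical solution of the perturbed equation. The fields $g_\eps$ are bounded in $\cC^\gamma$ and tend to zero in every $\cC^{\gamma'}$ with $\gamma'<\gamma$.

\begin{thm}\label{thm-sharp}
Let $\gamma_j^*-\theta_*<\gamma\le\gamma_j^*$. There is $c_1>0$ such that, along a sequence $\eps\to0$,
\[
P\big(X^{\eps,2}_1-Z^2_1\ge c_1\eps^{2(\gamma-\gamma^*_j)}\big)\to1 .
\]
\end{thm}
\begin{zau}
Condition (B) holds uniformly for small $\eps$, since $\gamma>0$ when $j\le d$. Thus Theorem~\ref{thm-main}(b) is false at the exponent $\gamma_j^*$. For any $\gamma'<\gamma_j^*$, there are smooth coefficients converging in $\cC^{\gamma'}$ to constants whose solutions are not even tight, so the classical solution map has no continuous extension to $\cC^{\gamma'}$.

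The choice $j=2$ gives the exponent $(1-H)/(2H)$ of case (I). The choice $\alpha=1/2$, $j=d+1$, $\alpha_j=H$ gives the exponent $3/2-2H$ of case (II). There $b$ is constant, so the It\^o and Stratonovich equations coincide.
\end{zau}
\begin{proof}
Put $\delta=\eps^{\gamma+p_j-1}$ and $S=\eps^{-1/\alpha}$. The exponent of $\delta$ lies in $(0,\theta_*]$, so that
\[
\eps\delta^2S=\eps^{2(\gamma-\gamma_j^*)}\ge1,\qquad\delta^2S\ge\delta^{-1}\to\infty .
\]
Choose $\eps$ so that $S$ is a power of two. Choose also powers of two $L\asymp\delta^{-1/4}$ and $G\asymp\delta^{-1/16}$.

The processes $B_t=\eps^{-1}Z^1_{t/S}$ and $\bar B_t=\eps^{-p_j}Z^j_{t/S}$ are independent scalar fBms. Define
\[
\varphi_t=\eps^{-1}(X^{\eps,1}-Z^1)_{t/S},\qquad U_t=\eps^{-1}(X^{\eps,2}-Z^2)_{t/S},\qquad\zeta_t=\int_0^te^{\ii B}\,d\bar B .
\]
Then
\begin{equation}\label{phase}
d\varphi=\delta\re(e^{\ii\varphi}d\zeta),\qquad dU=\delta\im(e^{\ii\varphi}d\zeta).
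\end{equation}
We must show that $U_S\ge c_1\delta^2S$ with probability tending to one.

\emph{Expansion.} The process $\zeta$ is a geometric $p$-rough path for some $p\in(2,3)$. Let $\omega_I$ be its homogeneous $p$-variation norm on $I$. On unit intervals this norm has uniformly bounded moments. By subadditivity, $\norm{\omega_I}_q\le C_q\abs I$ for intervals with integer endpoints.

For an equation whose vector fields are bounded with all their derivatives, the error of the second-order Euler step is at most a constant times the cube of this norm of the driver \cite[Corollary~10.15]{FV}. Put $y_k=e^{\ii\varphi_{kL}}\zeta_{kL,(k+1)L}$ for $0\le k<S/L$. Since $\zeta$ is geometric, the Euler step for \eqref{phase} gives
\begin{equation}\label{expansion}
U_S=\delta\sum_k\im y_k+\frac{\delta^2}2\sum_k(\re y_k)^2+\mathcal R,\qquad E\abs{\mathcal R}\le C\delta^3L^2S=o(\delta^2S).
\end{equation}
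The same estimate gives $\norm{\varphi_{kL-G,kL}}_2\le C\delta G$, where we set $\varphi_t=0$ for $t<0$.

\emph{The linear term.} Let $0\le u<v<v'$, and let $F\in L^2$ be determined by $(B,\bar B)$ up to time $u$. Apply Lemma~\ref{lem-split} to $(B,\bar B)$, with $m_0=1$, on the interval $[u,v]$. The product $F\zeta_{v,v'}$ depends on $\xi$ only through the factor $\exp(\ii c_0(v-u)^\alpha\xi)$. Therefore
\begin{equation}\label{decor}
\abs{E[F\zeta_{v,v'}]}\le e^{-c_0^2(v-u)^{2\alpha}/2}\norm F_2\norm{\zeta_{v,v'}}_2 .
\end{equation}
Applied to unit increments of $\zeta$, this gives $E\abs{y_k}^2\le CL$.

Put $\tilde y_k=e^{\ii\varphi_{kL-G}}\zeta_{kL,(k+1)L}$. Then $E\abs{y_k-\tilde y_k}\le C\delta G\sqrt L$. For $l\le k-2$, inequality \eqref{decor} with $[u,v]=[kL-G,kL]$ shows that $E[\tilde y_k\overline{\tilde y_l}]$ is smaller than any power of $\eps$. Hence $E|\sum\tilde y_k|^2\le CS$, and
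\[
E\Big|\sum_ky_k\Big|\le C\big(\delta SG/\sqrt L+\sqrt S\big)=o(\delta S).
\]
So the first term in \eqref{expansion} is $o(\delta^2S)$ in $L^1$.

\emph{The quadratic term.} Let $\cG_k$ be generated by the whole path $B$ and by $\bar B$ up to time $kL$. The variables $(\re y_k)^2-E[(\re y_k)^2\mid\cG_k]$ are martingale differences. Their sum has $L^2$ norm at most $CL^2\sqrt{S/L}=o(S)$. It remains to bound the conditional expectations from below.

Fix a nonzero real $f\in C_c^\infty(0,1)$, and for integers $r\ge0$ put $f_r=f(\cdot-r)$ and $z_r=\int e^{\ii B_t}f'_r(t)\,dt$. By \eqref{CM} with index $\alpha_j$, periodization and Parseval's identity, the squared Cameron--Martin norm of $\sum t_rf_r$ is at most $C\sum t_r^2$. As in Lemma~\ref{lem-split}, for each $k$ we may therefore write
\[
\bar B=\widehat B+c_2\sum_{kL\le r<(k+1)L}\xi_rf_r .
\]
Here $c_2>0$ does not depend on $k$ or $L$, and the $\xi_r$ are independent standard Gaussian variables, independent of $(B,\widehat B)$.

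The pair $(B,\widehat B)$ determines $\cG_k$. It also determines $\zeta_{kL,(k+1)L}-c_2\sum\xi_rz_r$, because $\zeta$ is the limit of the integrals along piecewise linear interpolations, and these are linear in $\bar B$. Thus
\[
E[(\re y_k)^2\mid\cG_k]\ge c_2^2\sum_{kL\le r<(k+1)L}\big(\re(e^{\ii\varphi_{kL}}z_r)\big)^2\ge c_2^2\sum_{kL\le2r<(k+1)L}q_r,
\]
where
\[
q_r=\min_{\abs w=1}\Big(\big(\re(wz_{2r})\big)^2+\big(\re(wz_{2r+1})\big)^2\Big).
\]
The variable $q_r$ is a fixed bounded function of the increments of $B$ on $[2r,2r+2]$. So the sequence $(q_r)$ is stationary and ergodic, and its law does not depend on $\eps$.

Moreover, $Eq_0>0$. To see this, take a path $B$ with $z_0\ne0$ and $B_{t+1}=B_t+\pi/2$ on the support of $f$. Then $z_1=\ii z_0$ and $q_0>0$. The claim follows because $q_0$ is continuous in the path and fBm has full support among continuous paths starting at zero.

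By the ergodic theorem, $\sum_k(\re y_k)^2\ge c_2^2S\,Eq_0/4$ with probability tending to one. Together with \eqref{expansion}, this proves the theorem.
\end{proof}

\end{document}
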